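\documentclass[a4paper,11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\calG}{\mathcal G}
\newcommand{\calB}{\mathcal B}

\title{Shuffle-Exchange Networks Need $2n+\Omega(\log n)$ Stages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d(k,n)$ be the number of shuffle-exchange stages needed to realize every permutation of $k^n$ inputs. Chojecki refuted the conjecture $d(k,n)=2n-1$ for $n=3$ and $k\ge3$, leaving open the original binary conjecture and all larger $n$. First, we prove $d(2,n)\ge2n$ for every $n\ge5$, and $d(k,n)\ge2n$ for all $k,n\ge3$. Together with known upper bounds this gives $d(2,5)=10$ and decides every case of the conjecture: it holds exactly when $n=2$, or $k=2$ and $n\le4$. Second, we show that no additive constant repairs it. For every $k\ge2$ and $n\ge161$,
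\[
 d(k,n)>2n+\tfrac12\log_k(n/161).
\]
The proof turns a routing into a closed lattice walk of signed area zero, and shows that every such walk overloads the network.
\end{abstract}
\maketitle

\section{The binary counterexample}

Throughout, $k,n\ge2$ and $A$ is an alphabet with $k$ letters. As in \cite{Cho26}, permutations act on the right, $\sigma$ is the shuffle $x_1x_2\cdots x_n\mapsto x_2\cdots x_nx_1$, and $\calG\le\Sym(A^n)$ consists of the permutations that change only the last letter of a word. The least $d$ with $(\sigma\calG)^d=\Sym(A^n)$ is denoted by $d(k,n)$. This equality persists when $d$ increases, so one permutation outside $(\sigma\calG)^d$ proves $d(k,n)>d$. The first two sections treat $d=2n-1$. The main result, Theorem \ref{thm:main}, treats longer networks, so we set up the notation for
\[
 d=2n-1+e,\qquad e\ge0.
\]

Suppose that $\pi\in(\sigma\calG)^d$, and fix a factorization, which we call a routing of $\pi$. A packet is an input $x$ together with its output $y=x^\pi$. Each stage deletes the first letter of the position of a packet and appends a letter. The successive positions are therefore the windows of length $n$ in a word
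\[
 x_1\cdots x_n\;z_1\cdots z_{n-1+e}\;y_1\cdots y_n,
\]
and each window, as a function of the packet, is a bijection onto $A^n$.

Call $x_nx_{n-1}\cdots x_1$ the input address of the packet, and $y_1y_2\cdots y_n$ its output address. An input cell of depth $\mu$ is the set of packets whose input address has a given prefix of length $\mu$. Output cells are defined in the same way. For $1\le\lambda,\mu\le n$, the window condition gives
\begin{equation}\label{eq:windows}
\begin{aligned}
 &z_1\cdots z_{n-\mu}&&\text{is bijective on each input cell of depth }\mu,\\
 &z_{e+\lambda}\cdots z_{n-1+e}&&\text{is bijective on each output cell of depth }\lambda.
\end{aligned}
\end{equation}
When $\lambda+\mu\le n+1-e$, put
\[
 z[\lambda,\mu]=z_{e+\lambda}\cdots z_{n-\mu}.
\]
This possibly empty word is a subword of both words in \eqref{eq:windows}. Hence it is equidistributed on each output cell of depth $\lambda$ and on each input cell of depth $\mu$.

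All our examples have the following form. Choose $g\ge1$ with $2g\le n+1-e$, and a permutation $\varphi$ of $A^g$. Each $\omega\in A^g$ defines a \emph{bundle}, with input address $\omega$ and output address $\varphi(\omega)$. Start with any permutation of $A^n$ that sends inputs with address prefix $\omega$ to outputs with address prefix $\varphi(\omega)$, for every $\omega$. Choose a cyclic list $B_1,\ldots,B_M$ of distinct bundles and one packet $p_i$ in each $B_i$, and redirect $p_i$ to the former output of $p_{i+1}$, with indices modulo $M$. Call the result $\pi$. The bundles $B_i$ and the packets $p_i$ are \emph{special}, and we say that $p_i$ leaves $B_i$ and enters $B_{i+1}$. Since $e+g\le n-g+1$, for $\lambda,\mu\le g$ we have
\begin{equation}\label{eq:cover}
 z[\lambda,\mu]\text{ determines, and is determined by, the pair }\bigl(z[\lambda,g],\,z[g,\mu]\bigr).
\end{equation}
For a set $\calB$ of bundles, let $\In(\calB)$ and $\Out(\calB)$ be the unions of the corresponding input cells and output cells of depth $g$.

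\begin{lemma}[Conservation]\label{lem:conserve}
Let $1\le\lambda,\mu\le g$. Suppose that $\Out(\calB)$ is a union of output cells of depth $\lambda$ and that $\In(\calB)$ is a union of input cells of depth $\mu$. In every routing of $\pi$, the word $z[\lambda,\mu]$ takes the same multiset of values on $\{p_{i-1}:B_i\in\calB\}$ as on $\{p_i:B_i\in\calB\}$.
\end{lemma}

\begin{proof}
The sets $\Out(\calB)$ and $\In(\calB)$ have equal size, and $z[\lambda,\mu]$ is equidistributed on both. They contain the same nonspecial packets. Removing these leaves the two sets in the statement.
\end{proof}

The hypothesis on outputs is automatic when $\lambda=g$, and the hypothesis on inputs is automatic when $\mu=g$.

\begin{theorem}\label{thm:binary}
For every $n\ge5$, one has $d(2,n)\ge2n$.
\end{theorem}

\begin{proof}
Take $e=0$ and $g=3$. Let $I_1,I_2,I_3,I_4$ be the input cells with prefixes $00,01,10,11$, and let $O_1,O_2,O_3,O_4$ be the output cells with prefixes $00,10,01,11$. The cells of depth one, which we call halves, are
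\[
 I_1\cup I_2,\qquad I_3\cup I_4,\qquad O_1\cup O_3,\qquad O_2\cup O_4.
\]
A bundle or packet has type $ij$ if it goes from $I_i$ to $O_j$. Define $\varphi$ by
\[
\begin{array}{c|cccccccc}
 \omega&000&001&010&011&100&101&110&111\\
 \varphi(\omega)&000&001&100&110&010&111&101&011\\ \hline
 \text{type}&11&11&22&24&33&34&42&43
\end{array}
\]
and let $B_1,B_2,B_3$ have input addresses $000,010,100$. The special packets $p_1,p_2,p_3$ then have types $12,23,31$. Suppose that $\pi$ has a routing, and write $z_1\cdots z_{n-1}=uwv$, where $u$ and $v$ are single bits.

Apply Lemma \ref{lem:conserve} to the bundles ending in $O_i$, and to the bundles starting in $I_i$, for $i=1,2,3$. It shows that $p_1,p_2,p_3$ agree in $z[2,3]$ and in $z[3,2]$. By \eqref{eq:cover} they have the same $w=z[2,2]$. Moreover, $B_2$ is the only special bundle ending in $O_2\cup O_4$, and $B_3$ is the only one starting in $I_3\cup I_4$. The lemma, applied to $z[1,3]$ and $z[3,1]$, therefore gives
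\begin{equation}\label{eq:uv}
 u(p_1)=u(p_2),\qquad v(p_2)=v(p_3).
\end{equation}

From now on consider only packets with $w=w(p_1)$. By \eqref{eq:windows}, each $I_i$ contains two of them, with different $u$; each $O_j$ contains two, with different $v$; and each half contains four, with different pairs $(u,v)$. The second packet in $I_1$ has type $11$; call it $q_{11}$. The two packets in $I_4$ end in $O_2\cup O_3$. Since $p_1\in O_2$ and $p_2\in O_3$, one has type $42$ and the other has type $43$; call them $q_{42}$ and $q_{43}$.

Label each packet by its pair $(u,v)$ minus that of $p_2$, modulo $2$, so that $p_2$ has label $00$. Each of $p_1,p_3$ shares a half with $p_2$, so by \eqref{eq:uv} their labels are $01$ and $10$, respectively. The packet $q_{11}$ shares $I_1$ with $p_1$ and $O_1$ with $p_3$, so its label is $11$. The half $O_1\cup O_3$ contains $p_2,p_3,q_{11},q_{43}$, so $q_{43}$ has label $01$. Finally, $q_{42}$ shares $I_4$ with $q_{43}$ and $O_2$ with $p_1$, so its label is $10$. Now $q_{42}$ and $p_3$ have the same label and both lie in $I_3\cup I_4$, a contradiction.
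\end{proof}

Thus the binary shuffle-exchange conjecture fails for the nine-stage network on $32$ inputs. The known bound $d(2,n)\le3n-5$ for $n\ge4$ \cite{NgoDu01,OPG} shows that $d(2,5)=10$.

\section{Larger alphabets}

When there are at least three cells of depth one, two special packets suffice.

\begin{theorem}\label{thm:nonbinary}
For all $k\ge3$ and $n\ge3$, one has $d(k,n)\ge2n$.
\end{theorem}

\begin{proof}
Take $e=0$ and $g=2$, and let $I_1,\ldots,I_k$ and $O_1,\ldots,O_k$ be the input and output cells of depth one. Choose $\varphi$ so that a bundle $B_1$ goes from $I_1$ to $O_1$, a bundle $B_2$ goes from $I_2$ to $O_2$, and all $k$ bundles starting in $I_3$ end in $O_1\cup O_2$. This is possible because $k+2\le2k$. Use the cyclic list $B_1,B_2$, so that $p_1\in I_1\cap O_2$ and $p_2\in I_2\cap O_1$.

Suppose that $\pi$ has a routing. Lemma \ref{lem:conserve}, applied to the bundles ending in $O_1$ and to those starting in $I_1$, shows that $p_1$ and $p_2$ agree in $z[1,2]$ and $z[2,1]$. Hence they have the same word $z_1\cdots z_{n-1}$. By \eqref{eq:windows}, some packet of $I_3$ also has this word. That packet shares an output cell of depth one with $p_1$ or $p_2$, contrary to \eqref{eq:windows}.
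\end{proof}

\begin{corollary}\label{cor:classification}
For $k,n\ge2$, the equality $d(k,n)=2n-1$ holds if and only if $n=2$ or $(k,n)\in\{(2,3),(2,4)\}$.
\end{corollary}

\begin{proof}
The values $d(k,2)=3$, $d(2,3)=5$ and $d(2,4)=7$ are known \cite{OPG,RV87,LT89,NgoDu01,DaiShen08}. Theorems \ref{thm:binary} and \ref{thm:nonbinary} cover every other pair.
\end{proof}

\section{Walks and area}

To go beyond $2n$ stages we need an inequality for lattice walks. Let $W=w_1\cdots w_\ell$ be a word in left letters $L_1,L_2,\ldots$ and right letters $R_1,R_2,\ldots$. A \emph{walk along $W$} is a sequence $(a_v,b_v)$, $0\le v\le\ell$, of pairs of nonnegative integers such that
\[
\begin{aligned}
 b_v&=b_{v-1},&\max(a_v,i)&=\max(a_{v-1},i)&&\text{if }w_v=L_i,\\
 a_v&=a_{v-1},&\max(b_v,j)&=\max(b_{v-1},j)&&\text{if }w_v=R_j.
\end{aligned}
\]
So $L_i$ lets the first coordinate move freely within $\{0,\ldots,i\}$, and fixes it if it exceeds $i$. The \emph{cost} of step $v$ is $\max(i-a_{v-1},0)$ in the first case and $\max(j-b_{v-1},0)$ in the second. The cost of the walk is the sum of the costs of its steps, and its \emph{area} is $\sum_v a_v(b_v-b_{v-1})$.

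For $i,j\ge1$ define
\[
 W(i,0)=L_i,\qquad W(0,j)=R_j,\qquad W(i,j)=W(i,j-1)\,R_j\,L_i\,W(i-1,j).
\]
By induction, $W(i,j)$ has length $3\binom{i+j}{i}-2$, its left letters have indices at most $i$, and its right letters have indices at most $j$.

\begin{proposition}[Area inequality]\label{prop:area}
Consider a walk along $W(i,j)$ from $(a,b)$ to $(a',b')$, and put $\bar a=\max(a,i)$ and $\bar b=\max(b,j)$. Then
\begin{equation}\label{eq:area}
 \mathrm{area}+\mathrm{cost}\ge(\bar a+1)(\bar b-b)-a'(\bar b-b')+(\bar a-a).
\end{equation}
In particular, a walk along $W(s,s)$ from $(0,0)$ to $(0,0)$ with area zero has cost at least $s(s+2)$.
\end{proposition}

\begin{proof}
No step raises a coordinate by more than its cost. If $j\ge1$, the letter $R_j$ occurs, and the total cost up to and including that occurrence is at least $j-b$. Hence the cost is always at least $\bar b-b$, and likewise at least $\bar a-a$.

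If $i=0$ or $a>i$, the first coordinate is constantly $\bar a$. The area is then $a(b'-b)$, and \eqref{eq:area} reduces to $\mathrm{cost}\ge\bar b-b$. If $j=0$ or $b>j$, the second coordinate is constantly $\bar b$, the area is zero, and \eqref{eq:area} reduces to $\mathrm{cost}\ge\bar a-a$.

It remains to treat $i,j\ge1$, $a\le i$ and $b\le j$, which we do by induction on $i+j$. Let the walk be at $(\xi,\eta)$ after $W(i,j-1)$, at $(\xi,\eta')$ after the following $R_j$, and at $(\xi',\eta')$ after the following $L_i$. Write $\max(b,j-1)=j-\varepsilon$, where $\varepsilon\in\{0,1\}$. The rules of a walk give $\xi\le i$, $\eta\le j-\varepsilon$ and $\eta'\le j$. The contributions to $\mathrm{area}+\mathrm{cost}$ from $W(i,j-1)$, from $R_jL_i$, and from $W(i-1,j)$ are at least
\begin{gather*}
 (i+1)(j-\varepsilon-b)-\xi(j-\varepsilon-\eta)+(i-a),\\
 \xi(\eta'-\eta)+(j-\eta)+(i-\xi),\\
 i(j-\eta')-a'(j-b'),
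\end{gather*}
respectively. For the third bound we used $\max(\xi',i-1)+1\ge i$ and dropped the last, nonnegative, term of \eqref{eq:area}. The sum of the three bounds minus the right side of \eqref{eq:area} is
\[
 (i-\xi)(j-\eta'+1-\varepsilon)+(j-\varepsilon-\eta)\ge0.\qedhere
\]
\end{proof}

\section{The logarithmic lower bound}

We now build a permutation whose special packets must trace a walk along $W(s,s)$. Conservation will force the area to vanish, while the capacity of the network will bound the cost.

Fix $k\ge2$ and $e\ge1$, and put
\[
 r=k^{e-1},\qquad s=4r-1,\qquad \delta=10r,\qquad Q=k^\delta,\qquad g=(2s+2)\delta=80r^2.
\]
Assume $n\ge2g+e-1$. Write $W(s,s)=w_1\cdots w_\ell$, and call a position $v$ left or right according to the letter $w_v$. We have $\ell+1<3\binom{2s}{s}\le3\cdot2^{8r-3}$, and $3(2r+1)(4r-1)\le8\cdot4^r$ for every integer $r\ge1$. Hence
\begin{equation}\label{eq:Q}
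 (2r+1)s(\ell+1)<2^{10r}\le Q.
\end{equation}

Read addresses in groups of $\delta$ letters, called digits. There are $Q$ digits, and a bundle address consists of $2s+2$ of them. Reserve $\ell$ digits as \emph{markers} and name them $1,\ldots,\ell$. Split the other digits as evenly as possible into two sets $T_L$ and $T_R$, and fix $o_L\in T_L$ and $o_R\in T_R$. For $S\in\{L,R\}$ and $1\le t\le s$, let $C_{S,t}$ be the set of strings of $t$ digits that contain no marker and begin in $T_S$. By Bernoulli's inequality and \eqref{eq:Q},
\begin{equation}\label{eq:C}
 |C_{S,t}|\ge\frac{(Q-\ell-1)^t}{2}\ge\frac{Q^t}{2}\Bigl(1-\frac{s(\ell+1)}{Q}\Bigr)>\frac{rQ^t}{2r+1}.
\end{equation}

For each position $v$, say with $w_v=S_i$, and each $c\in C_{S,i}$, define three addresses by concatenation:
\[
 \alpha(v,c)=c\,v\,o_S^{\,2s+1-i},\qquad
 \beta(v,c)=v\,c\,o_S^{\,2s+1-i},\qquad
 \zeta(v,c)=o_S^{\,s+1}\,c\,v\,o_S^{\,s-i}.
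\]
Each contains exactly one marker, in place $i+1$, $1$ and $s+i+2$, respectively. It follows that all these addresses are distinct, and that the addresses $\alpha(v,c)$ and $\beta(v,c)$ are already distinguished from one another by their first $s+1$ digits. Let $\varphi$ act on each triple by
\[
 \beta\mapsto\alpha\mapsto\zeta\mapsto\beta\quad\text{if $v$ is left},\qquad
 \alpha\mapsto\beta\mapsto\zeta\mapsto\alpha\quad\text{if $v$ is right},
\]
and let it fix every other address. The special bundle $B(v,c)$ goes from input address $\beta(v,c)$ to output address $\alpha(v,c)$ if $v$ is left, and from $\alpha(v,c)$ to $\beta(v,c)$ if $v$ is right. Thus the right-hand rules are the left-hand rules with inputs and outputs interchanged.

List the special bundles by increasing $v$ and, for fixed $v$, in lexicographic order of $c$. This cyclic list defines $\pi$. Let $q_v$ be the special packet leaving the last bundle of position $v$, and put $q_0=q_\ell$. Then $q_{v-1}$ enters the first bundle of position $v$.

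Suppose that $\pi$ has a routing with $2n-1+e$ stages. For $1\le t\le s+1$ put
\[
 f_t=z[t\delta,g],\qquad h_t=z[g,t\delta].
\]
Lemma \ref{lem:conserve} applies to $f_t$ and the set of bundles with a given output prefix of $t$ digits. It also applies to $h_t$ and the set of bundles with a given input prefix of $t$ digits. When such a set contains a run of consecutive special bundles, the packets inside the run appear in both multisets and cancel. Only the packet entering the run and the packet leaving it remain.

No two special bundles have the same output prefix of $s+1$ digits, or the same input prefix of $s+1$ digits. Therefore
\begin{equation}\label{eq:constant}
 f_{s+1}\text{ and }h_{s+1}\text{ are constant on the special packets.}
\end{equation}
Since $f_{t+1}$ is a subword of $f_t$, and $h_{t+1}$ of $h_t$, there are unique $a_v,b_v\in\{0,\ldots,s\}$ such that
\[
 f_t(q_v)=f_t(q_0)\iff t>a_v,\qquad h_t(q_v)=h_t(q_0)\iff t>b_v.
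\]

\begin{lemma}\label{lem:walk}
The sequence $(a_v,b_v)$ is a walk along $W(s,s)$ from $(0,0)$ to $(0,0)$, and its area is zero.
\end{lemma}

\begin{proof}
The endpoints are $(0,0)$ because $q_\ell=q_0$. Let $w_v=L_i$. The special bundles whose input address begins with the marker $v$ are exactly the $B(v,c)$, and they form one run. Hence $h_1(q_v)=h_1(q_{v-1})$, and so $b_v=b_{v-1}$. For $t>i$, the output prefix of $t$ digits of $B(v,c)$ begins with $cv$, so it belongs to no other special bundle. Applying Lemma \ref{lem:conserve} to each $B(v,c)$ in turn gives $f_t(q_v)=f_t(q_{v-1})$. Thus $\max(a_v,i)=\max(a_{v-1},i)$. Right letters are treated symmetrically.

Consider the addresses whose first digit lies in $T_R$ or is the marker of a right position. They form a $\varphi$-invariant set. If $\calB$ is the corresponding set of bundles, then both $\In(\calB)$ and $\Out(\calB)$ are unions of cells of depth $\delta$. The special bundles in $\calB$ are those of the right positions. By Lemma \ref{lem:conserve}, as $v$ ranges over the right positions, $z[\delta,\delta]$ takes the same multiset of values on the packets $q_{v-1}$ as on the packets $q_v$. This word determines every $f_t$ and $h_t$, so the multisets of pairs $(a_{v-1},b_{v-1})$ and $(a_v,b_v)$ also agree. Consequently
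\[
 \mathrm{area}=\sum_{v\text{ right}}a_v(b_v-b_{v-1})=\sum_{v\text{ right}}(a_vb_v-a_{v-1}b_{v-1})=0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cost}
The cost of this walk is at most $4rs$.
\end{lemma}

\begin{proof}
For $1\le t\le s$, let $V_t$ be the set of positions $v$ with $w_v=L_i$ for some $i\ge t$, and let $\rho_t$ be the number of $v\in V_t$ with $a_{v-1}<t$. A step with $w_v=L_i$ is counted by $\rho_t$ exactly when $a_{v-1}<t\le i$. Thus the left steps have total cost $\rho_1+\cdots+\rho_s$. We show that $\rho_t\le2r$.

Fix $t$. Call a special packet \emph{good} if it enters a bundle of a left position and has the same value of $f_t$ as $q_0$. For $c\in C_{L,t}$, the special bundles with output prefix $c$ are the $B(v,c')$ with $v\in V_t$ and $c'$ beginning with $c$. For each $v\in V_t$ these form a nonempty run. Let $N(c)$ be the number of these $|V_t|$ runs whose entering packet is good. For the lexicographically first $c$, the entering packets are the $q_{v-1}$, so $N(c)=\rho_t$. The packets leaving the runs for $c$ are those entering the runs for its successor. Hence Lemma \ref{lem:conserve} gives $N(c)=\rho_t$ for every $c$. Different runs have different entering packets, so there are at least $\rho_t|C_{L,t}|$ good packets.

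Let $Y$ be the set of packets whose output address begins in $T_L$. Let $X$ be the set of packets whose input address begins in $T_L$ but does not begin with $o_L^{\,s+1}$. No special packet lies in $X$, because the input address of a special bundle begins with a marker or with a digit of $T_R$. A bundle address occurring as an input prefix in $X$ is either fixed by $\varphi$, or equals $\alpha(v,c)$ for a left $v$ and is sent to $\zeta(v,c)$. In both cases its image begins in $T_L$. Therefore
\[
 X\subseteq Y,\qquad |Y\setminus X|=k^{n-(s+1)\delta}.
\]
The word $z[t\delta,(s+1)\delta]$ has length $n+1-e-t\delta-(s+1)\delta$. It is equidistributed on $X$ and on $Y$, so it takes each value exactly $k^{e-1+t\delta}=rQ^t$ times on $Y\setminus X$.

Every good packet lies in $Y\setminus X$. The good packets agree in $f_t$ by definition and in $h_{s+1}$ by \eqref{eq:constant}, so they agree in $z[t\delta,(s+1)\delta]$ by \eqref{eq:cover}. It follows that $\rho_t|C_{L,t}|\le rQ^t$. By \eqref{eq:C} the integer $\rho_t$ is less than $2r+1$, and the left steps cost at most $2rs$.

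For the right steps, interchange inputs with outputs, $L$ with $R$, $a$ with $b$, and $f$ with $h$, and count the packets leaving the runs in place of those entering them. By Lemma \ref{lem:conserve} the two counts are equal for each $c\in C_{R,t}$, and the leaving packets have input addresses beginning in $T_R$, as the interchanged argument requires. So the right steps also cost at most $2rs$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $k\ge2$ and $e\ge1$. If $n\ge160k^{2e-2}+e-1$, then $d(k,n)\ge2n+e$. In particular, for every $k\ge2$ and $n\ge161$,
\[
 d(k,n)>2n+\tfrac12\log_k(n/161).
\]
\end{theorem}

\begin{proof}
The hypothesis says that $n\ge2g+e-1$, so the permutation $\pi$ above is defined. If it had a routing with $2n-1+e$ stages, Proposition \ref{prop:area} and Lemmas \ref{lem:walk} and \ref{lem:cost} would give
\[
 s(s+2)\le\mathrm{cost}\le4rs=s(s+1),
\]
which is impossible. For the second assertion take $e=1+\lfloor\frac12\log_k(n/161)\rfloor$. Then $160k^{2e-2}+e-1\le161k^{2e-2}\le n$.
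\end{proof}

Hence $d(k,n)-2n\to\infty$ for every fixed $k$. The case $e=1$ shows that, for $n\ge160$ and any switch size, two full passes through the $n$-stage omega network do not realize all permutations. The numerical constants have not been optimized.

\section{Literature and applications}

The conjecture goes back to the work of Stone \cite{Stone71} and Bene\v{s} \cite{Benes75}; accounts of its history are given in \cite{OPG,Cho26}. The binary case $n=3$ was proved by Raghavendra--Varma and Linial--Tarsi \cite{RV87,LT89}, and the case $n=4$ by Ngo--Du and Dai--Shen \cite{NgoDu01,DaiShen08}. A proof for all $n$ was claimed by \c{C}am \cite{Cam03} and found to be flawed by Bao--Hwang--Li \cite{BHL06}. Theorem \ref{thm:binary} shows that the statement itself is false. Earlier results are used here only for the positive half of Corollary \ref{cor:classification}, for the upper bound in $d(2,5)=10$, and in the discussion below.

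The closest earlier work is Chojecki's theorem that $d(k,3)=6$ for $k\ge3$ \cite{Cho26}, which includes the case $n=3$ of Theorem \ref{thm:nonbinary}. We know of no other previous improvement on the general lower bound $2n-1$. His example consists of full bundles of parallel edges, altered by one exchange, and his proof compares the colors in input and output blocks. Our family of permutations and Lemma \ref{lem:conserve} develop that idea. To pass to longer words we fix the two halves of the middle word by separate cuts and use long cycles of special packets at many depths. The description of routings by windows is the balanced-matrix formulation of Linial and Tarsi \cite{LT89}. The Pascal-type recursion for $W(i,j)$ is similar in shape to one used by P\'alv\"olgyi for indecomposable coverings \cite{Pal10}.

Theorem \ref{thm:binary} also bears on the graph form $R(L)\le2F(L)$ of the Bene\v{s} conjecture, where $F(L)$ and $R(L)$ are the least numbers of copies of a two-stage graph $L$ whose concatenation is externally connected and rearrangeable, respectively. This inequality is refuted in \cite{Cho26} by bottleneck graphs of degree at least five. Under the correspondence between partitions and graphs described there, the shuffle-exchange network comes from the de Bruijn graph on $A^{n-1}$, which has $F=n-1$ and $R=d(k,n)-1$. So the inequality already fails in degree two: the binary de Bruijn graph on $16$ vertices has $F=4$ and $R=9$.

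For $k=2$, a uniformly random element of $\sigma\calG$ is one step of the Thorp shuffle on $2^n$ cards. Counting switch settings shows that $2n-O(1)$ steps are needed before every ordering of the deck is possible. Theorem \ref{thm:main} raises this to $2n+\frac12\log_2n-O(1)$, and gives the same lower bound for mixing in separation distance. It gives no new bound for total variation distance.

We have not determined the asymptotics of $d(k,n)$. The best upper bounds known to us remain $3n-3$ in general and $3n-5$ for $k=2$, $n\ge4$ \cite{OPG,NgoDu01}. In particular, the question in \cite{Cho26} whether $d(k,n)=3n-3$ for $k\ge3$ is still open; its first undecided case is now $d(k,4)\in\{8,9\}$. Theorem \ref{thm:main} rules out $2n+O(1)$, and leaves open whether $d(k,n)=(2+o(1))n$ for fixed $k$.

\end{document}
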